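\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\pfstep}[1]{\par\vspace{.5em}\noindent{\it #1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\mathrm d}
\newcommand{\m}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\fo}{\mathring f}
\newcommand{\ao}{\mathring a}
\newcommand{\wo}{\mathring w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
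\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Collisions of arbitrarily many null dust shells]{Collisions of arbitrarily many null dust shells\\ in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider Cauchy data for the Einstein equations, \emph{with no symmetry}, which describe finitely many disjoint shells of null dust. Each shell may also carry an impulsive gravitational wave. We construct a solution of the Einstein--null dust system which extends beyond the region where the shells cross. The number of shells is arbitrary, and any number of them may pass through one point. Their strength is also arbitrary, provided that the collision takes place close enough to the initial slice. The theory of Luk and Rodnianski, which rests on a double null foliation, allows two shells through a point.

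The solution is built one shell at a time. The main step is an existence theorem for the characteristic initial value problem in $H^{2+\ep}$, with data on a Lipschitz achronal hypersurface and in no particular gauge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the collision of lightlike shells of matter. Its results are the following.
\begin{enumerate}
\item We prove local existence for the Einstein--null dust system with \textbf{any finite number of crossing shells}, without symmetry. This includes three shells meeting along a curve and four shells meeting at a point.
\item We solve the \textbf{characteristic initial value problem at low regularity}, on hypersurfaces which may have edges and corners.
\item We deduce (1) from (2) by an \textbf{induction on the set of shells}, which uses causality in place of vector fields tangent to the shells.
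\end{enumerate}
We state the problem in \textbf{Section~\ref{sec:problem}} and describe the results in \textbf{Section~\ref{sec:intro.results}}. Earlier work is reviewed in \textbf{Section~\ref{sec:related}}, and the proof is sketched in \textbf{Section~\ref{sec:ideas}}.

\subsection{The problem}\label{sec:problem}

A null dust shell is a null hypersurface $\{u=0\}$ across which the metric is continuous, and on which
$$\Ric(g)=\sigma\,\delta(u)\,\ud u\otimes\ud u,\qquad \sigma\geq0.$$
The Weyl tensor may have a delta singularity on the same hypersurface; this is an impulsive gravitational wave. In either case the metric is not in $H^{3/2}_{loc}$, which is half a derivative short of the bounded $L^2$ curvature theorem \cite{KRS}.

Luk and Rodnianski \cite{LR3} gave the first local theory for shells outside symmetry. Their solutions are rough in two null variables and regular along the spheres of a double null foliation. Two crossing shells have a common tangent plane, and regularity along this plane drives the estimates. Three shells have only a common tangent line, and four in general have no common tangent direction. This leaves the following problem.

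\begin{problem}\label{prob}
Construct solutions of the Einstein--null dust system, without symmetry, in which three or more shells cross.
\end{problem}

There are two further obstacles. Triple interactions create new singularities, even for semilinear equations \cite{RR}, so one cannot expect a piecewise smooth solution. Also, wave coordinates are not available across a shell, because the contracted Christoffel symbols jump by $\sigma\,\ud u$.

\subsection{Main results}\label{sec:intro.results}

\begin{theorem}\label{thm:intro}
Fix a ball in $\R^3$ and finitely many planes which do not meet each other inside it. Consider Cauchy data on the ball which are vacuum and smooth away from the planes, carry shells on the planes, and are close to flat data in a piecewise $C^5$ norm.

Then the data have a development $g\in C^{1/2}\cap H^1$ over the Minkowskian domain of dependence of any fixed smaller ball. The shells travel along $C^{1,1/2}$ null hypersurfaces $\{u_j=0\}$ and pass through each other, and
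$$\Ric(g)=\sum_j\sigma_j\,\delta(u_j)\,\ud u_j\otimes \ud u_j .$$
Each shell is separately conserved. Away from the shells, $g$ is in $H^{2+\ep}$ on every time slice.
\end{theorem}

The precise statement is Theorem~\ref{thm:main}. The planes can be placed so that all of them launch a shell towards the same point of the domain (Example~\ref{ex}). By scaling, the smallness assumption can be traded for closeness of the collision to the initial slice (Remark~\ref{rmk:scaling}). Thus Theorem~\ref{thm:intro} solves Problem~\ref{prob}. Some or all of the densities $\sigma_j$ may vanish, so impulsive gravitational waves are included.

\begin{theorem}\label{thm:intro2}
Prescribe a metric close to the Minkowski metric, together with its first derivatives, along an achronal Lipschitz graph whose slope has some positive fractional regularity. Suppose that the first derivatives are small in $H^{1+\ep}$ and that the Einstein equations can be satisfied on the graph. Then there is a solution to the future of the graph which is $H^{2+\ep'}$ in wave coordinates, for some $\ep'>0$.
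\end{theorem}

See Theorem~\ref{thm:goursat}. We point out what is \emph{not} proved here. We do not prove uniqueness, nor that the metric is Lipschitz. The constants and the exponent $\ep$ depend on the number and the position of the shells. In particular we do not treat general measure-valued dust, which \cite{LR3} allows when there are two families.

\subsection{Related works}\label{sec:related}

\subsubsection{Null shells}
The first shell solution is due to Synge \cite{Synge}. Symmetric collisions of two shells were found by Dray--'t~Hooft \cite{DtH} and Redmount \cite{Redmount}. The junction conditions, and the conservation law along a shell, are those of Barrab\`es--Israel \cite{BI}. As far as we know, \cite{LR3} is the only earlier existence theorem for crossing null shells without symmetry. For the relation with high-frequency limits see the survey \cite{HL}. Touati \cite{Touati} treats any finite number of families of null dust in that context, with regular densities.

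\subsubsection{Impulsive waves}
Khan--Penrose \cite{KP} found an explicit collision of two impulsive waves, and Luk--Rodnianski \cite{LR1,LR2} treated one and two waves without symmetry. Luk--Van de Moortel \cite{LVdM1,LVdM2} constructed the interaction of three small impulsive waves in vacuum under polarized $\mathbb U(1)$ symmetry, with a Lipschitz bound on the metric. They note that their method extends to more waves within the symmetry class, but that a genuine interaction of four waves lies outside it.

\subsubsection{The characteristic problem}
The smooth theory is due to Rendall \cite{Rendall}, and the loss of derivatives is studied in \cite{MzH}. H\"ormander \cite{Hormander} solved linear wave equations with finite energy data on Lipschitz achronal hypersurfaces; see also \cite{Nicolas,BW}. We borrow from him the device of making the hypersurface spacelike by a small change of speed. Czimek--Graf \cite{CG} treat the spacelike-characteristic problem for the Einstein equations at the level of $L^2$ curvature. The one deep result that we use is the theorem of Smith--Tataru \cite{ST} on the Cauchy problem in $H^{2+\ep}$.

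\subsection{Brief discussion of the proof}\label{sec:ideas}

\subsubsection{One shell at a time}
The position of a shell, and the jump of $\rd g$ across it, are determined by the spacetime in its past. For each set $I$ of shells we construct a spacetime which contains only those shells. To the past of the shell $i\in I$ it equals the spacetime for $I\setminus\{i\}$. What remains is the common future of all the shells in $I$. This region contains no shell, and its boundary is a polyhedral achronal hypersurface on which $g$ and $\rd g$ are known.

\subsubsection{The loss of derivatives}
A characteristic problem loses derivatives, and we solve many of them in succession. However, the loss affects only the regularity in excess of $H^2$: each step turns $H^{2+\ep}$ into $H^{2+\ep'}$. After finitely many steps we are still within the range of \cite{ST}. The Strichartz estimates which we need to the future of a characteristic hypersurface are obtained by applying \cite{ST} \emph{backwards} from a later time slice.

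\subsubsection{The gauge}
Each new region needs its own wave coordinates. Solving a wave equation for them would lose a derivative. It suffices, though, to satisfy the wave condition to second order on the boundary, and this problem is underdetermined elliptic. The reason is that a function whose frequencies are close to the light cone has a small trace on an achronal hypersurface (Lemma~\ref{lem:gauge}).

\subsubsection{The fronts}
The null hypersurfaces gain a derivative through the Raychaudhuri equation, as in \cite{KR,ST}. We first construct them using norms along curves, in which the other shells are harmless. We then subtract explicit jumps and prove Sobolev estimates.

\subsection{Outline of the paper}
\textbf{Section~\ref{sec:prelim}} contains the geometric identities and the function spaces. \textbf{Section~\ref{sec:ST}} recalls the theorem of Smith--Tataru and derives a trace estimate. The main theorems are stated in \textbf{Section~\ref{sec:main}}. The characteristic problem is solved in \textbf{Sections~\ref{sec:reduced} and~\ref{sec:gauge}}, and the fronts are constructed in \textbf{Section~\ref{sec:fronts}}. The induction is carried out in \textbf{Section~\ref{sec:induction}}.

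\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Graphs and shells}

We work on $\R\times\R^3$ with coordinates $(t,x)$. All metrics are uniformly close to the Minkowski metric $\m$. We write $\rd$ for the full gradient, $\nabla$ for the gradient in $x$, and $D$ for the Levi-Civita connection. Greek indices run from $0$ to $3$, and $k,l$ run from $1$ to $3$. We set $U_T=[0,T]\times\R^3$.

For a Lipschitz function $h$ on $\R^3$ put
$$u|_h(x)=u(h(x),x),\qquad n=\ud t-\ud h,\qquad T_k=\rd_k+\rd_kh\,\rd_t .$$
We identify $n$ with its metric dual. The graph of $h$ is \emph{achronal} if $g(n,n)\le0$ on it almost everywhere, and \emph{null} if $g(n,n)=0$. If $u\in H^1$, then $u(\cdot,x)$ is continuous for almost every $x$, so $u|_h$ is defined pointwise almost everywhere. On a null graph we define $\kappa$ by $D_nn=\kappa n$. We let $\theta$ be the trace of $Dn$ on any spacelike $2$-plane tangent to the graph. Then
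$$\Box_g(t-h)=\theta+2\kappa.$$

For a continuous metric in $H^1_{loc}$, the coordinate formula defines $\Ric(g)$ as a distribution. Suppose that
\begin{equation}\label{eq:structure}
\rd g=w+\sum_i\one_{\{t>f_i\}}\,n_i\otimes a_i,\qquad n_i=\ud t-\ud f_i ,
\end{equation}
where $w\in H^1_{loc}$, and $n_i$ and the symmetric tensors $a_i$ are continuous $H^1_{loc}$ functions of $x$. Suppose also that the graph of $f_i$ is null and that $a_i(n_i,\cdot)=0$ on it. Dropping the index $i$, the Christoffel symbols jump by
\begin{equation}\label{eq:C}
C^\rho_{\mu\nu}=\tfrac12\big(n_\mu a^\rho_\nu+n_\nu a^\rho_\mu-n^\rho a_{\mu\nu}\big).
\end{equation}
Since $n_\rho C^\rho_{\mu\nu}-n_\mu C^\rho_{\rho\nu}=-\frac12(\tr_ga)n_\mu n_\nu$, the singular part of $\Ric(g)$ is
\begin{equation}\label{eq:sing}
\sum_i\sigma_i\,\delta(t-f_i)\,n_i\otimes n_i,\qquad \sigma_i=-\tfrac12\tr_ga_i .
\end{equation}

\subsection{The Z4 system}

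Our intermediate spacetimes will violate the constraints. We therefore use the extension of the Einstein equations introduced in \cite{Z4}. Its unknowns are a metric $g$ and a $1$-form $Z$, and it reads
\begin{equation}\label{eq:Z4}
E(g,Z)_{\mu\nu}:=\Ric(g)_{\mu\nu}-D_{(\mu}Z_{\nu)}=0 .
\end{equation}
This system is covariant. Let $\Gamma(g)_\mu=g_{\mu\nu}g^{\rho\lambda}\Gamma^\nu_{\rho\lambda}$. Then $E(g,\Gamma(g))=0$ is the reduced Einstein system. After division by a scalar factor it takes the form
\begin{equation}\label{eq:reduced}
\cR(\phi):=A^{\mu\nu}(\phi)\rd_\mu\rd_\nu\phi-Q(\phi)(\rd\phi,\rd\phi)=0,\qquad \phi=g-\m,
\end{equation}
where $A$ is conformal to $g^{-1}$ and $A^{00}=-1$. Throughout, we write $q=(\rd g,Z)$.

\subsection{Jets along a graph}

A \emph{jet} along the graph of $h$ consists of a metric $\psi$ and a pair $q=(p,Z)$, all $H^1_{loc}$ functions of $x$, such that $\rd_k\psi=p_k+\rd_kh\,p_0$. It represents the values of $(g,\rd g,Z)$ on the graph. The higher derivatives compatible with it are
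\begin{equation}\label{eq:2jet}
\rd_\mu\rd_\nu g=V_{\mu\nu}+n_\mu n_\nu b,\qquad \rd_\mu Z=W_\mu+n_\mu\beta ,
\end{equation}
where the symmetric tensor $b$ and the $1$-form $\beta$ are free, and
$$V_{00}=0,\quad V_{0k}=\rd_kp_0,\quad V_{kl}=\rd_kp_l-\rd_kh\,\rd_lp_0,\quad W_0=0,\quad W_k=\rd_kZ .$$
Inserting \eqref{eq:2jet} in \eqref{eq:Z4} gives
\begin{equation}\label{eq:T}
E(T_k,T_l)=\cT_{kl}-\tfrac12g(n,n)\,b(T_k,T_l).
\end{equation}
Here $\cT$ is a linear combination of $\nabla q$ and $q\otimes q$, with coefficients that are smooth in $(\psi,\nabla h)$. The form $\beta$ contributes $-n_{(\mu}\beta_{\nu)}$ to $E$. So whenever \eqref{eq:T} vanishes, there is a unique $\beta$ for which $E=0$.

\begin{lemma}\label{lem:jump}
Let $(\psi,q)$ be a jet along a null graph $t=f(x)$ with $f\in C^1\cap H^2_{loc}$. Let $a\in C^0\cap H^1_{loc}$ satisfy $a(n,\cdot)=0$. Replacing $p$ by $p+n\otimes a$ changes $\cT$ by minus the tangential part of
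\begin{equation}\label{eq:jump}
D_na+\tfrac12\big(\theta+2\kappa+Z(n)\big)a+\tfrac12(\tr_ga)\,Dn .
\end{equation}
The tangential part of \eqref{eq:jump} annihilates $n$.
\end{lemma}

\begin{proof}
This is a pointwise identity between derivatives which exist almost everywhere, so we may compute as if everything were smooth. The new jet is that of $g+ua$, where $u=t-f$. The linearized Ricci tensor of $\dot g=ua$ is
$$\tfrac12\big(D^\rho D_\mu\dot g_{\nu\rho}+D^\rho D_\nu\dot g_{\mu\rho}-\Box_g\dot g_{\mu\nu}-D_\mu D_\nu\tr_g\dot g\big).$$
Evaluate it at $u=0$ on tangent vectors $X,Y$. The first term gives $a(Y,D_Xn)+(D_Xa)(Y,n)$, which vanishes because $a(\cdot,n)=0$. The same holds for the second term. The last two terms give $-D_na-\frac12(\Box_gu)a-\frac12(\tr_ga)Dn$.

The remaining terms in the Ricci tensor are quadratic in $n\otimes a$. They vanish, since $n$ is annihilated by $n$, $a$, $X$ and $Y$. By \eqref{eq:C}, the term $-D_{(\mu}Z_{\nu)}$ changes by $-\frac12Z(n)a$. The last assertion follows from $D_nn=\kappa n$ and $g(D_Xn,n)=0$.
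\end{proof}

\subsection{Function spaces}

We write $\|u\|_{H^{s+}}\ls\eta$ if $\|u\|_{H^{s+\ep}}\le C\eta$ for some $\ep>0$ and $C$, and similarly for $C^{0+}$. \textbf{In each statement, the exponents and constants in the conclusion depend only on those in the hypotheses and on the fixed geometry, and $\eta$ is small in terms of these.} The proof of the main theorem has finitely many steps, so $\eta$ can be chosen last.

We will often use the following consequence of interpolation, in which $\lambda\ge1$ is dyadic and $\ep,\delta>0$:
\begin{equation}\label{eq:interp}
\|u_\lambda\|_{L^2}\ls\lambda^{-\ep}\quad\text{and}\quad\|u_\lambda\|_{H^\delta}\ls\lambda^C\quad\Longrightarrow\quad\sum_\lambda\|u_\lambda\|_{H^{0+}}\ls1 .
\end{equation}
Recall also two facts about $H^\ep$ for $0\le\ep<\frac12$. It is invariant under bi-Lipschitz maps. It is preserved by multiplication by $C^{1/2}$ functions and by indicators of Lipschitz epigraphs.

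\begin{definition}
Given a norm $X$, a function $u$ is \emph{$X$-approximable of size $\eta$} if for every $\lambda\ge1$ we can write $u=u^\lambda+r^\lambda$ with $\|u^\lambda\|_{W^{1,\infty}}\ls\eta\lambda^C$ and $\|r^\lambda\|_X\ls\eta\lambda^{-\ep}$.
\begin{enumerate}
\item A bounded function is \emph{tame} if it is approximable of size $1$ in the uniformly local $L^1$ norm. The graph of $h$ is \emph{tame} if $|\nabla h|\le2$ and $\nabla h$ is tame.
\item Let $\omega$ be a unit vector and let $c_0\le\frac1{10}$ be a fixed constant. An \emph{$\omega$-curve} is a Lipschitz curve in $\R^4$, on an interval of bounded length, with $|\dot\gamma-(1,\omega)|\le c_0$. We let $\|r\|_\omega$ be the infimum of $\sup_\gamma\|\bar r\circ\gamma\|_{L^2}$ over Borel functions $\bar r$ with $|r|\le \bar r$ almost everywhere.
\item A \emph{coefficient} is a function $c\in C^{1/2}(\R^3)$ such that $u\mapsto u\nabla c$ maps $H^1$ to $H^{0+}$. We let $\|c\|_\cA$ be the sum of these two norms.
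\end{enumerate}
\end{definition}

Bounded H\"older functions and indicators of polyhedra are tame. Smooth functions of tame functions are tame, and so are compositions with bi-Lipschitz maps. Smooth functions of coefficients are coefficients. Multiplication by a coefficient is bounded on $H^{1+\ep}$ for all small $\ep$.

\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item Multiplication by a tame function maps $H^{0+}$ to $H^{0+}$. In particular, $c\in C^{1/2}(\R^3)$ is a coefficient if $\nabla c$ is a sum of products of tame functions and $H^1$ functions.
\item The maximum and the minimum of two tame graphs are tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be tame and let $u\in H^\ep$. We may take $v^\lambda$ bounded. The $L^p$ norms of $u$ on unit cubes are square summable for some $p>2$. Hence $\|(v-v^\lambda)u\|_{L^2}\ls\lambda^{-\ep'}$, while $\|v^\lambda u\|_{H^\ep}\ls\lambda^C$. Now use \eqref{eq:interp}. For the second assertion use $H^1\cdot H^1\subset H^{1/2}$.

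(2) Let $u$ be the difference of the two functions. We must show that $\one_{\{u>0\}}\nabla u$ is tame. Replace the indicator by a Lipschitz function of $u$ which differs from it only where $|u|<r$. Let $u_r$ be the truncation of $u$ at height $r$, and let $\varphi$ be a cutoff to a unit ball. Approximating $\nabla u$ and integrating by parts, we get
$$\int\varphi\,|\nabla u|^2\one_{\{|u|<r\}}=\int\varphi\,\nabla u\cdot\nabla u_r\ls\lambda^{-\ep}+r\lambda^C .$$
Take $r=\lambda^{-C-1}$.
\end{proof}

\begin{lemma}[Whitney extension]\label{lem:whitney}
Let $|\nabla F|\le2$, $0<\ep<1$ and $m\in\{1,2\}$. Let $\mathcal W^m$ be the space of arrays $(\varphi_\alpha)_{|\alpha|\le m}$ of $H^\ep(\R^3)$ functions such that
$$\rd_k\varphi_\alpha=\varphi_{\alpha+e_k}+\rd_kF\,\varphi_{\alpha+e_0}\qquad\text{for }|\alpha|<m.$$
Then $\mathrm{Tr}\,\Phi=(\rd^\alpha\Phi|_F)_\alpha$ is bounded from $H^{m+1/2+\ep}(\R^4)$ to $\mathcal W^m$, and it has a bounded right inverse $\mathrm{Ext}$. The bounds do not depend on $F$.
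\end{lemma}

\begin{proof}
The graph is a $3$-set. By the theorem of Jonsson--Wallin \cite[Chapters V--VII]{JW}, the trace space consists of the $L^2$ arrays whose Taylor remainders $R_\alpha$ satisfy
$$\iint_{|x-x'|<1}\frac{|R_\alpha(x,x')|^2}{|x-x'|^{3+2(m+\ep-|\alpha|)}}\,\ud x\,\ud x'<\infty ,$$
and there is a bounded linear extension operator. For $|\alpha|=m$ this is the $H^\ep$ condition. For $|\alpha|<m$, integrate the compatibility relations along the segment from $x'$ to $x$. This gives
$$|R_\alpha|\ls|x-x'|^{m-|\alpha|}\sum_{|\alpha'|=m}\int_0^1|\varphi_{\alpha'}(x'+r(x-x'))-\varphi_{\alpha'}(x')|\,\ud r,$$
and Minkowski's inequality finishes the proof.
\end{proof}

\section{Rough solutions of the reduced equations}\label{sec:ST}

\subsection{The theorem of Smith--Tataru}

\begin{theorem}[Smith--Tataru \cite{ST}]\label{thm:ST}
Fix $0<\ep<\frac12$ and a bounded time interval. Prescribe $(\phi,\rd_t\phi)$ at one time in the interval, with norm at most $\eta$ in $H^{2+\ep}\times H^{1+\ep}$. Then \eqref{eq:reduced} has a unique solution on the whole interval with
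\begin{equation}\label{eq:ST}
\|\phi\|_{L^\infty L^2}+\|\rd\phi\|_{L^\infty H^{1+\ep}}+\|\rd\phi\|_{L^2C^{\ep/2}}\ls\eta .
\end{equation}
Higher Sobolev regularity of the data persists.
\end{theorem}

In \cite[Section~1]{ST} this is stated for bounded data and short times, together with energy and Strichartz estimates for the linear equation $A^{\mu\nu}(\phi)\rd_\mu\rd_\nu v=0$. These estimates and Duhamel's formula give the linear bound \eqref{eq:ST}, and the result can then be iterated for small data. The unknown may be vector-valued; see also \cite[Section~1.2]{AIT}.

We call a solution satisfying \eqref{eq:ST} a \emph{rough solution}. It is $O(\eta)$ in $C^{1/2}$, and by the equation $\|\rd^2\phi\|_{L^\infty H^\ep}\ls\eta$.

\subsection{Energy and trace estimates}

Let $P=A^{\mu\nu}\rd_\mu\rd_\nu$, where $A$ is close to $\m$, $A^{00}=-1$ and $\|\rd A\|_{L^1L^\infty}\ls1$. The usual energy estimate gives
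\begin{equation}\label{eq:energy}
\|\rd v\|_{L^\infty H^r}\ls\|\rd v(t_0)\|_{H^r}+\|Pv\|_{L^1H^r},\qquad0\le r\le1 .
\end{equation}
The energy identity with multiplier $\rd_tv$ holds between any two Lipschitz graphs. The flux through the graph of $h$ is
\begin{equation}\label{eq:flux}
\frac12\int\Big(A^{kl}\,\rd_k(v|_h)\,\rd_l(v|_h)-A(n,n)\,(\rd_tv|_h)^2\Big)\,\ud x .
\end{equation}
Both terms are nonnegative if the graph is achronal. In that case the identity extends, by mollification in $x$, to all $v$ with $\rd v\in L^\infty L^2$ and $Pv\in L^1L^2$.

Differentiating \eqref{eq:reduced} gives $P\,\rd\phi=R(\phi)$, where $P=A^{\mu\nu}(\phi)\rd_\mu\rd_\nu$. Here $R(\phi)$ is a combination of $\rd\phi\cdot\nabla\rd\phi$ and $(\rd\phi)^3$ with coefficients smooth in $\phi$. (For the time derivative we use the equation to eliminate $\rd_t^2\phi$.) By the paraproduct decomposition,
\begin{equation}\label{eq:R}
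\|R(\phi)\|_{H^\ep}\ls\big(\|\rd\phi\|_{L^\infty}+\|\rd\phi\|_{L^\infty}^2\big)\|\rd\phi\|_{H^{1+\ep}}
\end{equation}
as long as $\|\phi\|_{C^{1/2}}$ is small.

\begin{proposition}\label{prop:trace}
If $\phi$ is a rough solution and $h$ is a tame achronal graph in its domain, then $\|\rd\phi|_h\|_{H^{1+}}\ls\eta$.
\end{proposition}

\begin{proof}
Let $v_\lambda=P_\lambda\rd\phi$ be the Littlewood--Paley pieces in $x$. We have the commutator bound
$$\|[A,P_\lambda]\nabla u\|_{L^2}\ls\lambda^{-r}\|\nabla A\|_{L^\infty}\|u\|_{H^r},$$
which is standard for $r=0,1$ and follows for $0<r<1$ by interpolation. Together with \eqref{eq:R}, it gives $\|Pv_\lambda\|_{L^1L^2}+\|\rd v_\lambda\|_{L^\infty L^2}\ls\eta\lambda^{-\ep}$. By \eqref{eq:flux},
$$\|\nabla(v_\lambda|_h)\|_{L^2}\ls\eta\lambda^{-\ep}.$$
On the other hand, $\rd v_\lambda$ is $O(\eta\lambda)$ in the spacetime $H^1$ norm, so its trace is $O(\eta\lambda)$ in $H^{1/2}$. By Lemma~\ref{lem:tame}, $\nabla(v_\lambda|_h)=(\nabla v_\lambda+\rd_tv_\lambda\nabla h)|_h$ is $O(\eta\lambda)$ in $H^{0+}$. Now use \eqref{eq:interp}. The $L^2$ norm of $\rd\phi|_h$ is bounded by the spacetime $H^1$ norm of $\rd\phi$.
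\end{proof}

\section{Main results}\label{sec:main}

\subsection{Collision of shells}

Fix $0<R_0<R_1$, and let $B$ be the closed ball of radius $R_1$ about the origin. Fix finitely many planes whose intersections with $B$ are nonempty and pairwise disjoint. Each plane has two signed distance functions. We list all of these as $\fo_1,\dots,\fo_N$, and we put
$$\omega_j=\nabla\fo_j,\qquad\Pi_j=\{\fo_j=0\}.$$
Thus $\{t=\fo_j\}$ are the Minkowskian null hyperplanes which issue from the planes. We call $i$ the \emph{twin} of $j$ if $\fo_i=-\fo_j$. Let $[u]_j$ be the limit of $u$ on $\Pi_j$ from $\{\fo_j<0\}$, minus its limit from $\{\fo_j>0\}$.

\begin{definition}\label{def:data}
\emph{Shell data of size $\eta$} consist of a continuous Riemannian metric $\bar g$ and a symmetric tensor $\bar k$ on $B$ with the following properties.
\begin{enumerate}
\item On each of the pieces into which the planes cut $B$, the vacuum constraint equations hold, and $\|\bar g-\delta\|_{C^5}+\|\bar k\|_{C^4}\le\eta$.
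\item On $\Pi_j\cap B$ we have $\bar g(\omega_j,\cdot)=\omega_j$, $[\rd_{\omega_j}\bar g]_j(\omega_j,\cdot)=0$ and $[\bar k]_j(\omega_j,\cdot)=0$.
\end{enumerate}
The initial jumps and densities are
$$\ao_j=[\bar k]_j-\tfrac12[\rd_{\omega_j}\bar g]_j,\qquad\mathring\sigma_j=-\tfrac12\tr_{\bar g}\ao_j .$$
\end{definition}

Our sign convention is that $\rd_tg=2\bar k$ for unit lapse and zero shift. The first two conditions in (2) hold in Gaussian coordinates. The third says that the shells have no momentum tangent to $\Pi_j$, and that $\bar k(\omega_j,\omega_j)$ is continuous. Disjoint surfaces close to the planes can be straightened by a change of coordinates, so nothing is lost by taking them to be exact planes.

\begin{theorem}\label{thm:main}
There exist $\eta_0,\ep,C>0$, depending only on $R_0$, $R_1$ and the planes, with the following property. For all shell data of size $\eta\le\eta_0$, there are a Lorentzian metric $g$ on
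$$\cK=\{t\ge0,\ t+|x|<R_0\},$$
functions $f_j(x)$ and symmetric tensors $a_j(x)$ such that the following hold in $\cK$.
\begin{enumerate}
\item The metric induces $(\bar g,\bar k)$ on $\{t=0\}$. The graph of $f_j$ is null and meets $\{t=0\}$ in $\Pi_j$. On this graph $a_j(n_j,\cdot)=0$, and $a_j=\ao_j$ on $\Pi_j$.
\item The decomposition \eqref{eq:structure} holds with $w\in H^1$, and
$$\|g-\m\|_{C^{1/2}}+\sup_t\|w(t)\|_{H^{1+\ep}}+\|f_j-\fo_j\|_{C^{1,1/2}}+\|a_j\|_{H^{1+\ep}\cap C^\ep}\le C\eta .$$
\item With $\sigma_j=-\frac12\tr_ga_j$, we have in the sense of distributions
$$\Ric(g)=\sum_{j=1}^N\sigma_j\,\delta(t-f_j)\,n_j\otimes n_j .$$
\item Along the graph of $f_j$,
\begin{equation}\label{eq:conservation}
n_j(\sigma_j)+(\theta_j+\kappa_j)\,\sigma_j=0 .
\end{equation}
In particular $\sigma_j\ge0$ if $\mathring\sigma_j\ge0$, and $\sigma_j\equiv0$ if $\mathring\sigma_j\equiv0$.
\end{enumerate}
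\end{theorem}

Equation \eqref{eq:conservation} says that the $j$-th term in (3) is divergence free. Theorem~\ref{thm:main} is proved in \textbf{Sections~\ref{sec:fronts} and~\ref{sec:induction}}.

\begin{example}\label{ex}
Take any finite number of planes tangent to the unit sphere at distinct points. They are disjoint in $B$ if $1<R_0<R_1$ and $R_1$ is close to $1$. All the ingoing null hyperplanes pass through $(1,0)$, which is an interior point of $\cK$. Any two or three of them meet transversally. So do any four whose points of tangency do not lie on a circle. By (2), these intersections persist in the solution.

For the data take $\bar k=0$ and $\bar g=U^4\delta$. Here $U-1$ is the Newtonian potential of small, smooth, compactly supported densities $\varrho_j\ge0$ on the planes, with $-\Delta U=\varrho_j\delta(\fo_j)$ near $\Pi_j\cap B$. After passing to Gaussian coordinates near each plane, these are shell data with $\mathring\sigma_j=2U^{-3}\varrho_j$. If each $\varrho_j$ is comparable to $\eta$ near the point of tangency, then all the shells have positive density where they cross near $(1,0)$.
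\end{example}

\begin{remark}\label{rmk:scaling}
Consider data on the ball $rB$ which are singular on the planes $r\Pi_j$. Suppose that $\bar g(0)=\delta$ and that the piecewise norms in Definition~\ref{def:data} are bounded by an arbitrary constant $M$. Then $(\bar g(rx),r\bar k(rx))$ are shell data of size $O(Mr)$. So the theorem applies to shells of any strength once $r$ is small.
\end{remark}

\subsection{The characteristic initial value problem}

\begin{theorem}\label{thm:goursat}
Let $F\ge0$ be a tame graph with $|\nabla F|\le1+C\eta$. Let $\psi$, $q_0$, $b$, $\beta$ be functions on $\R^3$ with
$$\|\psi-\m\|_{L^2}+\|q_0\|_{H^{1+}}+\|(b,\beta)\|_{H^{0+}}\ls\eta .$$
Suppose that on $\{F<T+2\}$ the pair $(\psi,q_0)$ is a jet, the graph is achronal, and the derivatives \eqref{eq:2jet} satisfy $E=0$. Then there is a solution $(g,Z)$ of \eqref{eq:Z4} on $U_T$ with the following properties.
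\begin{enumerate}
\item $\|g-\m\|_{H^2\cap C^{1/2}}+\|Z\|_{H^1}\ls\eta$, and $(g,q)|_F=(\psi,q_0)$ on $\{F\le T\}$.
\item $\|q|_h\|_{H^{1+}}\ls\eta$ for every tame achronal graph $h$ in $U_T$.
\item For every $\omega$, the function $q$ is $\|\cdot\|_\omega$-approximable of size $\eta$.
\item $(g,Z)=\Theta^*(\tilde g,\Gamma(\tilde g))$, where $\tilde g-\m$ is a rough solution and $\|\Theta-\mathrm{id}\|_{H^{7/2+}(\R^4)}\ls\eta$.
\end{enumerate}
\end{theorem}

Only the part of the solution in $\{t\ge F\}$ will be used, but it is convenient to have it on the whole slab. Theorem~\ref{thm:goursat} is proved in \textbf{Sections~\ref{sec:reduced} and~\ref{sec:gauge}}.

\section{The characteristic problem for the reduced equations}\label{sec:reduced}

\begin{theorem}\label{thm:reduced}
Let $0<\ep\le\frac14$ and $\|\Phi\|_{H^{5/2+\ep}(\R^4)}\ls\eta$. Let $F\ge-1$ with $|\nabla F|\le2$. Suppose that on $\{F\le T+\frac12\}$ the graph of $F$ is achronal for $A(\Phi)$ and $\cR(\Phi)|_F=0$. Then there is a rough solution $\phi$ on $[-2,T]\times\R^3$, with some exponent $\ep'>0$, such that
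$$(\phi,\rd\phi)|_F=(\Phi,\rd\Phi)|_F\quad\text{on }\{F\le T\}.$$
\end{theorem}

\begin{proof}
\pfstep{Step~1: Smooth spacelike data} Let $L$ be a large dyadic number and let $\delta=L^{-\ep}$. Put
$$\Phi^\delta(t,x)=\Phi\big(t/(1-\delta),x\big),\qquad \Phi_L=\sum_{\lambda\le L}\mathbf P_\lambda\Phi^\delta ,$$
where $\mathbf P_\lambda$ are the spacetime Littlewood--Paley projections. Let $F_L$ be the mollification of $(1-\delta)F$ at scale $1/L$. Write $u=t-F_L$, $n=\ud u$ and $\cD=\{u\ge0\}$.

For a fixed $A$, the function $\xi\mapsto A(\ud t-\xi,\ud t-\xi)$ is convex and equals $-1$ at $\xi=0$. Since $\Phi\in C^{1/2}$, Jensen's inequality gives
\begin{equation}\label{eq:spacelike}
A(\Phi_L)(n,n)\le-\delta+C\eta L^{-1/2}\le-\delta/2
\end{equation}
on the graph of $F_L$, wherever $F_L\le T+\frac14$.

We have the embeddings $H^{1/2+\ep}(\R^4)\subset L^2_xC^\ep_t$ and $H^{3/2+\ep}(\R^4)\subset L^4_xC^\ep_t$. They show that $\rd^\alpha\Phi_L|_{F_L}-\rd^\alpha\Phi|_F$ is $O(\eta\delta)$ in $L^2$ for $|\alpha|=2$, and in $L^4$ for $|\alpha|=1$. For $\alpha=0$ it is $O(\eta\delta)$ in $L^\infty$. Hence $e=\cR(\Phi_L)|_{F_L}$ is $O(\eta\delta)$ in $L^2(\{F_L\le T+\frac14\})$.

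We remove this error. Let $b=-\vartheta(F_L)\,e/A(n,n)$, where the cutoff $\vartheta$ equals $1$ up to $T+\frac18$ and $0$ beyond $T+\frac14$. Then
\begin{equation}\label{eq:b}
\|b\|_{L^2}\ls\eta,\qquad\big\||A(n,n)|^{1/2}b\big\|_{L^2}\ls\eta\delta^{1/2},\qquad\|b\|_{H^k}\ls\eta L^{C_k}.
\end{equation}
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and let $M=L^{C_*}$ for a large absolute constant $C_*$. Put
$$\Psi=\Phi_L+G,\qquad G=\tfrac12u^2\chi(Mu)\,b .$$
Then $\cR(\Psi)=0$ on $\{u=0,\ t\le T+\frac18\}$.

The functions $G$ and $\rd G$ are $O(\eta L^CM^{-1})$ in $L^\infty\cap L^\infty L^2$. Up to an error of the same size, $\rd^2G=\tilde\chi(Mu)\,b\,n\otimes n$ for some $\tilde\chi\in C_c^\infty$. Let $X$ be a primitive of $\tilde\chi^2$. Since $1\ls|A(n,n)|+|\nabla F_L|^2$, an integration by parts gives, for each $t$,
$$\int\tilde\chi(Mu)^2|b|^2\,\ud x\ls\eta^2\delta+\frac1M\Big|\int X(Mu)\operatorname{div}(|b|^2\nabla F_L)\,\ud x\Big|\ls\eta^2\delta .$$
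Thus $\|\rd^2G\|_{L^\infty L^2}\ls\eta L^{-\ep/2}$, while every Sobolev norm of $G$ is at most $\eta$ times a power of $L$.

We take $\ep'$ to be a small absolute multiple of $\ep$, so that the interpolations here and in Step~3 are valid. Then $\Psi$ satisfies
\begin{equation}\label{eq:Psi}
\sup_t\|(\Psi,\rd_t\Psi)(t)\|_{H^{2+\ep'}\times H^{1+\ep'}}+\|\rd^2\Psi\|_{L^2(\R^4)}+\|\rd\Psi\|_{L^2L^\infty}\ls\eta .
\end{equation}
Moreover
\begin{equation}\label{eq:RPsi}
\|R(\Psi)\|_{H^{\ep'}(\R^4)}\ls\eta^2 .
\end{equation}
Indeed, $R(\Phi_L)$ obeys this bound because $H^{3/2+\ep}\cdot H^{1/2+\ep}\subset H^{2\ep}$ on $\R^4$. The difference $R(\Psi)-R(\Phi_L)$ is $O(\eta^2L^CM^{-1/2})$ in $L^2(\R^4)$, and it is polynomially bounded in $H^1$.

\pfstep{Step~2: Strichartz estimates from the future} By \eqref{eq:spacelike}, the classical theory gives a smooth solution $\phi^{loc}$ near $\{u=0,\ t\le T\}$ with the Cauchy data of $\Psi$. We continue it into $\cD$. To do so, cut $\phi^{loc}$ off at small $|u|$, call the result $\phi^\flat$, and solve $\cR(\phi)=\one_{\{u<0\}}\cR(\phi^\flat)$ with zero data at $t=-2$. The source is smooth, and the solution equals $\phi^\flat$ in $\{u\le0\}$. It therefore remains smooth as long as $\phi$ stays small and $\rd\phi\in L^1L^\infty$ in $\cD$.

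From now on redefine $\phi=\Psi$ outside $\cD$. The equation determines the second derivatives on $\{u=0\}$. So $\phi-\Psi$ is $C^2$, and $(\phi,\rd_t\phi)(t)\in H^3\times H^2$. Let
$$\mathcal N(\tau)=\sup_{t\le\tau}\|(\phi,\rd_t\phi)(t)\|_{H^{2+\ep'}\times H^{1+\ep'}} .$$
This is continuous in $\tau$, and $\mathcal N(-2)\ls\eta$. Suppose that $\mathcal N(\tau)\le\eta^{2/3}$.

Let $\phi^\tau$ be the solution given by Theorem~\ref{thm:ST} with the data of $\phi$ at time $\tau$. It is of class $H^3$. Future directed causal curves cannot leave $\cD$, so $\cD\cap\{t\le\tau\}$ lies in the past domain of dependence of $\cD\cap\{t=\tau\}$. By classical uniqueness, $\phi^\tau=\phi$ there. With \eqref{eq:Psi} we obtain
\begin{equation}\label{eq:strichartz}
\|\rd\phi\|_{L^2([-2,\tau];L^\infty)}\ls\eta^{2/3}.
\end{equation}

\pfstep{Step~3: Energy estimates} Let $P=A^{\mu\nu}(\phi)\rd_\mu\rd_\nu$. On $[-2,\tau]\times\R^3$ we have
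$$P\nabla(\phi-\Psi)=-\one_\cD P\nabla\Psi+\big(R(\phi)-R(\Psi)\big)+\one_\cD R(\Psi).$$
By \eqref{eq:R}, \eqref{eq:RPsi} and \eqref{eq:strichartz}, the last two terms are $O(\eta^{4/3})$ in $L^1H^{\ep'}$. Their contribution is controlled by \eqref{eq:energy}.

For the first term, write $\nabla\Psi$ as the sum of the pieces $\varphi=\nabla\mathbf P_\lambda\Phi^\delta$ for $\lambda\le L$, and of one more piece $\varphi=\nabla G$, to which we assign $\lambda=L$. For each piece, let $v$ solve $Pv=-\one_\cD P\varphi$ with zero data at $t=-2$. Then $v$ vanishes outside $\cD$. In $\cD$, the function $\varphi+v$ solves the homogeneous equation with the Cauchy data of $\varphi$.

The flux \eqref{eq:flux} of $\varphi$ through $\{u=0\}$ is $O(\eta^2\lambda^{-\ep})$. For the Littlewood--Paley pieces this follows from Bernstein's inequality in $t$. For $\nabla G$ it follows from \eqref{eq:b}, since $\nabla G$ vanishes on $\{u=0\}$. Also $\|\rd\varphi\|_{L^\infty L^2}\ls\eta\lambda^{-\ep/2}$ for every piece. Hence
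$$\|\rd v\|_{L^\infty L^2}\ls\eta\lambda^{-\ep/2}.$$
On the other hand, \eqref{eq:energy} gives
$$\|\rd v\|_{L^\infty H^{1/4}}\ls\|\one_\cD\rd^2\varphi\|_{H^{1/4}(\R^4)}\ls\eta\lambda^C .$$
We interpolate and sum over the pieces. This gives $\|\rd\nabla(\phi-\Psi)\|_{L^\infty H^{\ep'}}\ls\eta$. The equation controls $\rd_t^2\phi$ in $\cD$, and the lower order norms follow by integration in $t$. Therefore $\mathcal N(\tau)\ls\eta$. By continuity, the solution exists up to time $T$ and $\mathcal N(T)\ls\eta$.

\pfstep{Step~4: The limit} The solutions $\phi^T$ satisfy \eqref{eq:ST} uniformly in $L$. A subsequence converges locally uniformly, and in $H^1_{loc}$, to a rough solution $\phi$. The functions $\one_\cD(\phi^T-\Psi)$ are bounded in the spacetime $H^2$ norm, and they converge to $\one_{\{t\ge F\}}(\phi-\Phi)$. This function is therefore in $H^2$. It follows that $\phi-\Phi$ and its gradient vanish on the graph.
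\end{proof}

\section{Wave coordinates along an achronal hypersurface}\label{sec:gauge}

\begin{lemma}\label{lem:gauge}
Let $0<\ep<\frac12$ and $|\nabla F|\le1+C\eta$. Let $G-\m$ and $\bar Z$ be supported in a fixed time slab, with
$$\|G-\m\|_{H^{5/2+\ep}(\R^4)}+\|\bar Z\|_{H^{3/2+\ep}(\R^4)}\ls\eta.$$
Then there is a map $\Theta$ with $\|\Theta-\mathrm{id}\|_{H^{7/2+\ep}(\R^4)}\ls\eta$ such that $(\Box_G+\bar Z^\nu\rd_\nu)\Theta^\mu$ and its gradient vanish on the part of the graph of $F$ in the slab.
\end{lemma}

\begin{proof}
\pfstep{Step~1: Frequencies near the cone have a small trace} For a small $\rho>0$, let $\mathcal C$ be the Fourier projection to
$$\{\zeta=(\tau,\xi):\ |\zeta|\ge1/\rho,\ |\tau^2-|\xi|^2|\le\rho|\zeta|^2\}.$$
With the notation of Lemma~\ref{lem:whitney} for $m=1$, we claim that
\begin{equation}\label{eq:near}
\|\mathrm{Tr}\,\mathcal Cu\|_{\mathcal W^1}\ls(\rho+\eta)^{\ep/2}\|u\|_{H^{3/2+\ep}} .
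\end{equation}
Let $v_\lambda$ be a dyadic piece of $\mathcal Cu$ or of $\rd\,\mathcal Cu$, and let $\|\cdot\|$ be the norm of $L^2(\R^4)$. Then $\|v_\lambda|_F\|_{L^2}\ls\lambda^{1/2}\|v_\lambda\|$. The Minkowskian energy identity on $\{t>F\}$, whose flux is \eqref{eq:flux}, gives
$$\|\nabla(v_\lambda|_F)\|_{L^2}^2\le2\|\Box_\m v_\lambda\|\,\|\rd_tv_\lambda\|+C\eta\|\rd_tv_\lambda|_F\|_{L^2}^2\ls(\rho+\eta)\lambda^3\|v_\lambda\|^2 .$$
So the $H^1$ bound for $v_\lambda|_F$ is $(\rho+\eta)^{1/2}\lambda$ times the $L^2$ bound. These ratios form a geometric sequence, and Schur's test yields
$$\Big\|\sum_\lambda v_\lambda|_F\Big\|_{H^\ep}^2\ls(\rho+\eta)^\ep\sum_\lambda\lambda^{1+2\ep}\|v_\lambda\|^2 .$$
This proves \eqref{eq:near}.

\pfstep{Step~2: A right inverse} Let $\Box_1=e^{-t}\Box_\m e^t$. Its symbol $(\tau-i)^2-|\xi|^2$ never vanishes. Outside the set in Step~1, its modulus is at least $c_\rho(1+|\zeta|^2)$. Hence
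$$S=\Box_1^{-1}(1-\mathcal C)\,\mathrm{Ext}$$
is bounded from $\mathcal W^1$ to $H^{7/2+\ep}$. Moreover $\mathrm{Tr}\,\Box_1S=1-\mathrm{Tr}\,\mathcal C\,\mathrm{Ext}$. By \eqref{eq:near} we can fix $\rho$ so that this operator is within $\frac14$ of the identity.

The operator $\mathcal L=e^{-t}(\Box_G+\bar Z^\nu\rd_\nu)e^t$ differs from $\Box_1$ by $O(\eta)$ as a map from $H^{7/2+\ep}$ to $H^{3/2+\ep}$. This follows from the product estimates on $\R^4$. So $\mathrm{Tr}\,\mathcal LS$ is invertible, and we can solve
$$\mathrm{Tr}\,\mathcal LY^\mu=\mathrm{Tr}\big(e^{-t}(\Gamma(G)^\mu-\bar Z^\mu)\big),\qquad\|Y\|_{H^{7/2+\ep}}\ls\eta .$$
Put $\Theta^\mu=x^\mu+\vartheta(t)e^tY^\mu$, where $\vartheta\in C_c^\infty$ equals $1$ near the slab. Since $\Box_Gx^\mu=-\Gamma(G)^\mu$, this map has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:goursat}]
\pfstep{Step~1: Construction} By Lemma~\ref{lem:tame}, the derivatives \eqref{eq:2jet} are in $H^{0+}$. Multiply the arrays of $g-\m$ and $Z$, using the Leibniz rule, by a function of $t$ which equals $1$ up to $T+1$ and vanishes near $T+2$ and beyond. Lemma~\ref{lem:whitney} and a cutoff in time then give $(G,\bar Z)$ as in Lemma~\ref{lem:gauge}. On the part of the graph where $F\le T+1$, these fields have the prescribed jet and $E(G,\bar Z)=0$.

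The map $\Theta$ of Lemma~\ref{lem:gauge} is a diffeomorphism which is $C^1$ close to the identity. Since $\frac72>\frac42+1$, composition with $\Theta^{\pm1}$ preserves $H^s(\R^4)$ for $0\le s\le\frac72+\ep$ \cite{IKT}. So the push-forwards $\tilde G-\m$ and $\tilde Z$ obey the same bounds as $G-\m$ and $\bar Z$.

Now $(\Box_G+\bar Z^\nu\rd_\nu)\Theta^\mu$ is the composition of $\tilde Z^\mu-\Gamma(\tilde G)^\mu$ with $\Theta$. Thus $\tilde Z$ and $\Gamma(\tilde G)$ agree, with their gradients, on the image of the graph. By covariance, $E(\tilde G,\Gamma(\tilde G))=0$ there. We may therefore apply Theorem~\ref{thm:reduced} to $\Phi=\tilde G-\m$, up to time $T+\frac14$. Let $\tilde g-\m$ be the solution, and define $(g,Z)$ by (4). It solves \eqref{eq:Z4}, and it has the prescribed jet on the graph.

\pfstep{Step~2: Estimates} We have
\begin{equation}\label{eq:pullback}
q=c\cdot(\rd\tilde g\circ\Theta)+c\cdot\rd^2\Theta ,
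\end{equation}
where $c$ stands for smooth functions of $(\tilde g\circ\Theta,\rd\Theta)$. These functions are in $C^{1/2}$. Both $\rd\tilde g$ and $\rd^2\Theta$ are in $H^1\cap L^4$ on the slab, and (1) follows.

Let $h$ be tame and achronal. By Lemma~\ref{lem:whitney}, $\rd^2\Theta|_h\in H^{1+}$, so $\rd\Theta|_h$ is a coefficient. The image of the graph under $\Theta$ is therefore a tame achronal graph for $\tilde g$. The induced map of $\R^3$ is bi-Lipschitz with tame derivative, so it preserves $H^{1+}$. Proposition~\ref{prop:trace} now gives $(\rd\tilde g\circ\Theta)|_h\in H^{1+}$. By Lemma~\ref{lem:tame}, $c|_h$ is a coefficient. This proves (2).

For (3), cut off $\rd\tilde g$ to spatial frequencies at most $\lambda$. The low frequency part is Lipschitz with a polynomial bound. By \eqref{eq:ST}, the remainder is dominated by a function of $\Theta^0$ whose $L^2$ norm is $O(\eta\lambda^{-\ep'/2})$. Since $\Theta^0$ increases at a definite rate along $\omega$-curves, $\rd\tilde g\circ\Theta$ is approximable. The same argument applies to $\rd^2\Theta\in H^{3/2+\ep}(\R^4)\subset L^2_tC^\ep_x$. H\"older factors preserve approximability, so (3) follows from \eqref{eq:pullback}.
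\end{proof}

\section{The fronts}\label{sec:fronts}

\subsection{Spacetimes which contain some of the shells}

Fix $d>0$ such that each $\Pi_j\cap B$ is at distance at least $5d$ from every other plane. Fix $c_0$ so small that $t-\fo_i$ increases at a definite rate along $\omega_j$-curves whenever $\omega_i\neq\omega_j$. If $\omega_i=\omega_j$ and $i\ne j$, then $|\fo_i-\fo_j|\ge5d$.

Fix $R'\in(R_0,R_1)$. Multiply $(\bar g-\delta,\bar k)$ by a cutoff which is supported in $B$ and equals $1$ for $|x|\le R'$. This preserves condition (2) of Definition~\ref{def:data}, but not the constraints. Extend the resulting $\ao_j$ to a spatial tensor on $\R^3$ which is $O(\eta)$ in $C^4$ and is supported within distance $d$ of $\Pi_j\cap B$.

For $I\subset\{1,\dots,N\}$, we remove the shells which are not in $I$ by setting
$$\bar g_I=\bar g-\sum_{i\notin I}(-\fo_i)_+\,\ao_i,\qquad\bar k_I=\bar k-\frac12\sum_{i\notin I}\one_{\{\fo_i<0\}}\,\ao_i .$$
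The \emph{data for $I$} are $g=-\ud t^2+\bar g_I$, $\rd_tg=2\bar k_I$ and $Z=0$ at $t=0$. They agree with the data for $I\setminus\{i\}$ on $\{\fo_i\ge0\}$. If $\mathring q_I$ is the corresponding value of $q$, put
$$\wo_I=\mathring q_I-\sum_{i\in I}\one_{\{\fo_i<0\}}\big((\ud t-\ud\fo_i)\otimes\ao_i,\,0\big).$$
For twins $j,j'$ we have $\ao_j-\ao_{j'}=2[\bar k]_j$ and $\ao_j+\ao_{j'}=-[\rd_{\omega_j}\bar g]_j$. Hence $\wo_I$ is continuous, and $\|\wo_I\|_{H^{1+}}\ls\eta$.

\begin{definition}\label{def:front}
A \emph{$j$-front} of $g$ up to time $T$ is a function $f$ and a symmetric tensor $a$ on $\R^3$ with the following properties.
\begin{enumerate}
\item[(F1)] $(f,a)=(\fo_j,\ao_j)$ on $\{\fo_j\le0\}$. On $\{0\le f\le T\}$ the graph is null and $a(n,\cdot)=0$.
\item[(F2)] $\|f-\fo_j\|_{L^\infty}+\|\nabla f-\omega_j\|_\cA+\|a\|_{H^{1+}}+\|a\|_{C^{0+}}\ls\eta$.
\item[(F3)] Let $\Gamma\subset\R^3$ be a graph over $\omega_j^\perp$ whose gradient is bounded in $C^{1/2}$. On $\Gamma\cap\{0\le f\le T\}$, the functions $a$ and $\nabla f-\omega_j$ are restrictions of functions which are $O(\eta)$ in $H^{1+}(\Gamma)$.
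\item[(F4)] $a=0$ at all points with $f\le d$ which are within distance $d$ of a plane other than $\Pi_j$.
\end{enumerate}
We write $J=(n\otimes a,0)$ for the corresponding jump of $q$.
\end{definition}

\begin{definition}\label{def:I}
An \emph{$I$-spacetime} up to time $T$ is a pair $(g,Z)$ on $U_T$, together with an $i$-front $(f_i,a_i)$ up to time $T$ for each $i\in I$, such that the following hold with $w=q-\sum_{i\in I}\one_{\{t>f_i\}}J_i$.
\begin{enumerate}
\item[(S1)] $\|g-\m\|_{C^{1/2}\cap H^1}+\|w\|_{H^1}\ls\eta$. Off the fronts, $E(g,Z)=0$. At $t=0$ we have $g=-\ud t^2+\bar g_I$ and $w=\wo_I$.
\item[(S2)] $\|w|_h\|_{H^{1+}}\ls\eta$ for every tame achronal graph $h$ in $U_T$.
\item[(S3)] For $j\notin I$, the function $q$ is $\|\cdot\|_{\omega_j}$-approximable of size $\eta$ on $U_T\cap\{|t-\fo_j|\le d\}$.
\end{enumerate}
\end{definition}

The goal of this section is the following result.

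\begin{proposition}\label{prop:front}
Let $(g,Z)$ be an $I$-spacetime up to time $T$, and let $j\notin I$. Then $g$ has a $j$-front $(f,a)$ up to time $T-1$ with the following properties.
\begin{enumerate}
\item On $\{0\le f\le T-1\}$ the tangential part of \eqref{eq:jump} vanishes, and the jet $(g|_f,\,q|_f+J)$ has $\cT=0$.
\item Let $(f',a')$ be obtained in the same way from a second spacetime $(g',Z')$. Suppose that the two spacetimes agree on $\{0\le t\le\min(f_i,T)\}$, where $i\ne j$ and $f_i-\fo_i$ is $O(\eta)$ in $C^1$. Then $(f,a)=(f',a')$ wherever $\min(f,f')\le\min(f_i,T-1)$.
\end{enumerate}
\end{proposition}

After a rigid motion, $x=(s,y)\in\R\times\R^2$ and $\fo_j=s$. The indices $A,B,C$ refer to $y$. We construct $f$ for $s\ge0$, with $f=0$ at $s=0$. We write $H_i=\one_{\{f>f_i\}}$ and $\Gamma_i=\{f=f_i\}$.

If $i$ is the twin of $j$, or if $\omega_i=\omega_j$, then $H_i$ is constant for $s>0$. All other $i\in I$ are called \emph{crossing}. For these, (F4) shows that $a_i$ vanishes near $\Gamma_i\cap\{s=0\}$.

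\subsection{The basic identities}

Suppose for the moment that $(g,Z)$ is smooth. The graph of $f$ is null if
\begin{equation}\label{eq:eikonal}
\rd_sf=\Lambda(g|_f,\nabla_yf),
\end{equation}
where $\Lambda$ is smooth and $\Lambda(\m,\xi)=\sqrt{1-|\xi|^2}$. The generators project to the integral curves of the vector field $\ell=\rd_s+\ell^A\rd_A$, which is the projection of $n/n^1$.

Let $\chi=\nabla_y^2f$ and $\gamma_{AB}=g(T_A,T_B)$. Below, $c$ denotes any smooth function of $(g|_f,\nabla f)$, and we write $q$ for $q|_f$. Differentiating \eqref{eq:eikonal} gives
\begin{equation}\label{eq:first}
\ell(\nabla f)=c\cdot q,\qquad\ell(g|_f)=c\cdot q,\qquad\nabla^2f=c\cdot(\chi,q).
\end{equation}
Put
\begin{equation}\label{eq:z}
z=\theta+Z(n)=-\gamma^{AB}\chi_{AB}-\gamma^{AB}\,\Gamma^\rho_{\mu\nu}T_A^\mu T_B^\nu n_\rho+Z(n)=-\gamma^{AB}\chi_{AB}+c\cdot q .
\end{equation}
The Raychaudhuri equation is $n(\theta)=\kappa\theta-|Dn|_\gamma^2-\Ric(n,n)$, and $\kappa=c\cdot q$. Also $\Ric(n,n)=E(n,n)+n(Z(n))-\kappa Z(n)$. Hence
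\begin{equation}\label{eq:ray}
\ell z=\mathcal Q(\chi,q)-E(n,n)/n^1 ,
\end{equation}
where $\mathcal Q$ is a quadratic form with coefficients $c$.

\subsection{Existence of the null hypersurface}

\begin{lemma}\label{lem:exist}
There is a solution $f$ of \eqref{eq:eikonal} on $[0,T-\frac14]\times\R^2$ with $f=0$ at $s=0$ and $\|f-s\|_{C^{1,1/2}}\ls\eta$. It has the following properties, for some $\alpha>0$.
\begin{enumerate}
\item The flow map $(s,y)\mapsto(s,Y(s,y))$ of $\ell$ is $O(\eta)$ close to the identity in $C^{1,\alpha}$. The $L^2$ norms of $\chi$ and $q$ along its integral curves are $O(\eta)$.
\item $\|\nabla f-\omega_j\|_\cA+\|g|_f-\m\|_\cA\ls\eta$, and \eqref{eq:first} holds.
\item Let $\zeta_i=-\sigma_i\,g(n_i,n)$ on $\Gamma_i$, and let $z_0$ be the value of $z$ at $s=0$ given by the data. Then
\begin{equation}\label{eq:ray.int}
z=z_0^\flat+\ell^{-1}\mathcal Q(\chi,q)+\sum_{i\ \mathrm{crossing}}H_i\,\zeta_i^\flat .
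\end{equation}
\end{enumerate}
Here $\ell^{-1}$ is integration along $\ell$ from $s=0$. The symbol $\flat$ denotes the extension which is constant along $\ell$, and $\zeta_i^\flat=0$ on curves which do not cross $\Gamma_i$.
\end{lemma}

\begin{proof}
\pfstep{Step~1: Mollification} For $t<0$ and $0<s<d$, extend the spacetime by $g=-\ud t^2+\bar g_I+2t\bar k_I$ and $Z=0$. The data are regular for these $s$, so $E=O(\eta)$ in this region. The jet is continuous across $t=0$.

Let $g_L$, $Z_L$, $q_L$ be mollifications at scale $1/L$ in which the value at $X$ is an average over points $X+\zeta$ with $\zeta^0<0$ and $\zeta^1>0$. Then the twin front is never seen from $\{s\ge0\}$. Near $\{t=s=0\}$, only the explicit extension is seen. By \eqref{eq:sing},
$$E(g_L,Z_L)=\sum_{i\ \mathrm{crossing}}\big(\sigma_i\,\delta(t-f_i)\,n_i\otimes n_i\big)_L+\mathcal E_L$$
near $\{t=s\}$. We claim that for some $\alpha\in(0,\frac12)$, and for all $\omega_j$-curves $\gamma$ close to $\{t=s\ge0\}$,
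\begin{equation}\label{eq:comm}
\|\rd^k\mathcal E_L\circ\gamma\|_{L^1}\ls\eta L^{k-\alpha},\qquad k=0,1 .
\end{equation}

The region $t<0$ affects a part of $\gamma$ of length $O(1/L)$, and its contribution obeys \eqref{eq:comm}. The rest of $\mathcal E_L$ is a commutator, which we estimate as in \cite{CET}. Let $g^*(X)$ and $q^*(X)$ be the mean square oscillations of $g$ and $q$ on the support of the mollifier at $X$. By (S1), (S3) and the Poincar\'e inequality,
$$|g^*|\ls\eta L^{-1/2},\qquad\|g^*\circ\gamma\|_{L^2}\ls\eta L^{-1},\qquad\|q^*\circ\gamma\|_{L^2}\ls\eta L^{-\alpha}.$$
Now $E=\rd\big(c_1(g)q\big)+c_2(g)qq$. Expand both nonlinearities about $(g_L(X),q_L(X))$. Their affine parts commute with mollification, and each derivative of a mollified quantity costs a factor $L$. So the commutator and its $k$-th derivatives are bounded by
$$L^{k+1}\big(g^*q^*+(g^*)^2|q_L|\big)+L^k\big((q^*)^2+(g^*)^2|q_L|^2\big).$$
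This proves \eqref{eq:comm}.

\pfstep{Step~2: Norms along curves} Consider curves $\gamma(s)=(s,y(s))$ in $[0,s_*]\times\R^2$ with $|\dot y|\le c_0/2$. For continuous $v$, let
$$\|v\|_{(\alpha)}=\sup_\gamma\|v\circ\gamma\|_{L^2}+\sup_{\gamma\ne\gamma'}\frac{\|v\circ\gamma-v\circ\gamma'\|_{L^2}}{\|\gamma-\gamma'\|_{L^\infty}^\alpha}.$$
The family of curves is convex and invariant under translations in $y$. So this norm is equivalent to $\sup_\lambda\lambda^\alpha\sup_\gamma\|P_\lambda v\circ\gamma\|_{L^2}$, where $P_\lambda$ now acts in $y$. The proof is the same as for H\"older spaces. Therefore
\begin{equation}\label{eq:schauder}
\|\chi\|_{(\alpha)}\ls\|\Delta_yf\|_{(\alpha)}+\|\nabla_yf\|_{L^\infty}.
\end{equation}

\pfstep{Step~3: Uniform bounds} Solve \eqref{eq:eikonal} for $g_L$ by the method of characteristics. Suppose that $|\nabla f-\omega_j|\le\eta^{2/3}$ and $\|\chi\|_{(\alpha)}\le\eta^{2/3}$ on $[0,s_*]\times\R^2$. The curves of Step~2 then lift to $\omega_j$-curves on the graph. After decreasing $\alpha$, (S3) gives $\|q_L|_f\|_{(\alpha)}\ls\eta$. The first equation of \eqref{eq:first} then improves the first assumption to $|\nabla f-\omega_j|\ls\eta$.

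By \eqref{eq:first}, $\nabla^2f$ and $\nabla\ell$ are $O(\eta^{2/3})$ in $\|\cdot\|_{(\alpha)}$. Gr\"onwall's inequality shows that the flow of $\ell$ is bi-Lipschitz, and bounded in $C^{1,\alpha}$. Also $\nabla f$ is bounded in $C^{1/2}$. To see this, note that two points at distance $r$ can be joined by two admissible segments of length $O(r)$, unless $s_*\ls r$. In that case, compare both points with $s=0$.

We now integrate \eqref{eq:ray} along the flow. The initial value of $z$ is $O(\eta)$ in $C^1$. The integral of $\mathcal Q$ is $O(\eta^{4/3})$ in $L^\infty_sC^\alpha_y$. By \eqref{eq:comm}, the integral of $\mathcal E_L$ is $O(\eta)$ in the same space, and it tends to zero uniformly.

The contribution of the shell $i$ is an average over the translations $\zeta$ in the mollifier. For each $\zeta$, the translated generator crosses the shell at most once, transversally, at a parameter $s_\zeta(y)$ which is Lipschitz in $y$. It contributes $-\one_{\{s>s_\zeta(y)\}}\,\sigma_i\,n_i(n)$, evaluated at the crossing. The amplitude is $O(\eta)$ in $C^\alpha$, by (F2). The indicator is bounded in $\|\cdot\|_{(1/2)}$, by transversality.

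Hence $\|z\|_{(\alpha)}\ls\eta$. Since $\gamma^{AB}$ is close to $\delta^{AB}$ in $C^{1/2}$, \eqref{eq:z} and \eqref{eq:schauder} give $\|\chi\|_{(\alpha)}\ls\eta$. This improves the second assumption. The characteristic equations are smooth and the flow is bi-Lipschitz, so $f$ stays smooth. The solution therefore exists up to $s=T-\frac14$, and all the bounds above hold with $\eta$ in place of $\eta^{2/3}$.

\pfstep{Step~4: The limit} Along a subsequence, the functions $f$ and the flows converge in $C^1_{loc}$. By Step~2, $\chi$ converges in $L^2_{loc}$. Since $w\in H^1$, the functions $q_L|_f$ converge in $L^2_{loc}$ to $q|_f=w|_f+\sum_iH_iJ_i$. This proves (1), \eqref{eq:first} and (3).

For (2), the function $P_{\le\lambda}\chi$ is $O(\eta\lambda)$ in $C^{1/2}$, and the remainder is $O(\eta\lambda^{-\alpha})$ in $L^\infty_yL^2_s$. Since $H^1\subset L^2_yL^\infty_s$, \eqref{eq:interp} shows that multiplication by $\chi$ maps $H^1$ to $H^{0+}$. The same is true of $q|_f$. Indeed, (S2) applies to the graph of $f$, truncated at a constant height, and gives $w|_f\in H^{1+}$ for $s\le T-\frac12$. On the remaining range we use (S3) as for $\chi$. Now (2) follows from \eqref{eq:first}.
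\end{proof}

\subsection{Sobolev regularity}

From now on we work on $\Omega=[0,T-\frac12]\times\R^2$. We fix $\ep>0$ small compared with all the exponents obtained so far. Let $\cP$ be the space of functions
$$u_0+\sum_{i\ \mathrm{crossing}}H_iu_i,\qquad u_0,u_i\in H^{1+\ep}(\Omega),$$
with the natural norm. By (S2) and (F2), $\|q|_f\|_\cP\ls\eta$.

\begin{lemma}\label{lem:transport}
Let $u$ be an element of $\cP$, or a product of two elements. Then $\ell^{-1}u\in H^{1+\ep}(\Omega)\cap C^{0+}$, and its restriction to any surface as in \textup{(F3)} is in $H^{1+}$. The bounds are linear or bilinear, respectively.
\end{lemma}

\begin{proof}
The flow is $C^{1,\alpha}$, so we may use it as a coordinate system and take $\ell=\rd_s$. Then $\Gamma_i=\{s=s_i(y)\}$. After extending $f-f_i$ beyond $\Omega$, the function $s_i$ is defined on $\R^2$ and is $O(\eta)$ close in $C^{1,\alpha}$ to an affine function.

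These affine functions are nonzero and pairwise distinct, because the slope is the stereographic projection of $\omega_i$, and the planes are distinct. So each of the sets $\{s_i>0\}$ and $\{s_i>s_k\}$ is a Lipschitz half-plane, or is empty, or is $\R^2$. Its indicator is a multiplier on $H^\ep$.

It suffices to treat $u=\one_{\{s>\varsigma(y)\}}u_1u_2$, where $\varsigma$ is the maximum of $0$ and at most two of the $s_i$. (The linear case is the same with $u_2=1$.) Extend $u_1,u_2$ to $\R^3$, with compact support in $s$. Let $U=\int_0^su_1u_2\,\ud s'$. Then
\begin{equation}\label{eq:U}
\ell^{-1}u=U(\max(s,\varsigma(y)),y)-U(\varsigma(y),y).
\end{equation}
Since $H^{1+\ep}(\R^2)$ is an algebra, $u_1u_2\in L^1_sH^{1+\ep}_y$. Also $u_1u_2\in H^{1/2}(\R^3)$, and $u_1,u_2\in L^r_sL^\infty_y$ with $\frac1r=\frac12-\frac\ep2$. Hence $U\in H^{1+\ep}\cap C^{0+}$ for bounded $s$.

For any Lipschitz function $\varrho(y)$ we have
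$$\nabla_y\big[U(\varrho(y),y)\big]=(\nabla_yU)(\varrho,y)+(u_1u_2)(\varrho,y)\,\nabla\varrho .$$
We claim that $(\nabla_yU)(\varrho,y)$ and $(u_1u_2)(\varrho,y)$ are in $H^\ep(\R^2)$. The second is a product of two $H^{1/2+\ep}$ traces, so it is in $H^{2\ep}$. For the first, take a difference in $y$ with step $\xi$. The difference in the second argument is controlled by the $L^1_sH^\ep_y$ norm of $\nabla_y(u_1u_2)$. The difference in the first argument is at most
$$\int_{|s-\varrho(y)|\le C|\xi|}\big(|u_1||\nabla u_2|+|u_2||\nabla u_1|\big)\,\ud s .$$
By H\"older's inequality and the Sobolev embedding in $s$, this is $O(|\xi|^{\ep/2}|\xi|^\ep)$ in $L^2_y$. The claim follows.

Take $\varrho=\varsigma$, whose gradient is a multiplier on $H^\ep$. Then \eqref{eq:U} gives the bound in $H^{1+\ep}(\Omega)$. A surface as in (F3) is a $C^{1,\alpha}$ graph $s=\varsigma'(y)$. Take $\varrho=\max(\varsigma',\varsigma)$, whose gradient is tame by Lemma~\ref{lem:tame}. This gives the bound on the surface.
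\end{proof}

By \eqref{eq:first} and Lemma~\ref{lem:transport}, the functions $\nabla f-\omega_j$ and $g|_f-\m$ have the trace property in (F3). The surface $\Gamma_i$ is transversal to both $\omega_i$ and $\omega_j$. So (F3) for the front $i$ shows that $\zeta_i\in H^{1+}(\Gamma_i)$. As $\zeta_i$ vanishes near $s=0$, we may regard $\zeta_i^\flat$ as a function of size $O(\eta)$ in $H^{1+\ep}(\Omega)$. Its values on curves which leave $\Omega$ before crossing $\Gamma_i$ play no role.

\begin{lemma}\label{lem:chi}
We have $\|\chi\|_\cP\ls\eta$.
\end{lemma}

\begin{proof}
\pfstep{Step~1: The jumps} For crossing $i$, the quantity $g(n_i,n)$ is bounded away from zero. Put
$$\nu_i=\nabla(f-f_i),\qquad K_i=-\frac{a_i(n,n)}{2g(n_i,n)}\,\nu_i\otimes\nu_i ,$$
so that $\|K_i\|_{H^{1+\ep}}\ls\eta$. We claim that on $\Gamma_i$, replacing $(\chi,q)$ by $(K_i,J_i)$ in the right-hand side of \eqref{eq:z} gives $\zeta_i$.

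Indeed, $\nu_i$ is the restriction of $n_i$ to the graph of $f$. By \eqref{eq:C}, the quantity in question is the $\gamma$-trace of the tangential tensor
$$S=-K_i-\tfrac12\big(n_i\otimes a_i(n,\cdot)+a_i(n,\cdot)\otimes n_i-g(n_i,n)\,a_i\big).$$
The choice of $K_i$ gives $S(n,\cdot)=0$. So the trace may be computed on any spacelike $2$-plane tangent to the graph. On the plane orthogonal to both $n$ and $n_i$ we have $S=\frac12g(n_i,n)a_i$. Since $a_i(n_i,\cdot)=0$, its trace there is $\frac12g(n_i,n)\tr_ga_i=\zeta_i$. This proves the claim.

Let $X_{AB}=\chi_{AB}-\sum_iH_i(K_i)_{AB}$. If an $H^{1+\ep}$ function vanishes on $\Gamma_i$, then its product with $H_i$ is in $H^{1+\ep}$. So \eqref{eq:z}, \eqref{eq:ray.int} and the claim give
\begin{equation}\label{eq:trX}
\gamma^{AB}X_{AB}=-\ell^{-1}\mathcal Q(\chi,q)+r,\qquad\|r\|_{H^{1+\ep}(\Omega)}\ls\eta .
\end{equation}

\pfstep{Step~2: The elliptic equation} First we check that $\chi\in L^2(\Omega)$. By \eqref{eq:first}, $\nabla_yf\in L^2$. Let $\varphi=e^{-\rho\sqrt{1+|y|^2}}$ with $0<\rho\le1$. Integration by parts in $y$ gives $\|\varphi\chi\|_{L^2}\ls\|\varphi\Delta_yf\|_{L^2}+\eta$. By \eqref{eq:z}, \eqref{eq:ray.int} and Lemma~\ref{lem:exist}(1), the right-hand side is $\ls\eta\|\varphi\chi\|_{L^2}+\eta$. Now let $\rho\to0$.

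Thus $\chi=\mathbf R(\chi_{CC})$, where $\mathbf R_{AB}=\rd_A\rd_B\Delta_y^{-1}$. This operator is bounded on $H^r(\Omega)$ for all $r\ge0$.

Let $M=\sum_iH_iK_i$, a symmetric $3\times3$ tensor. Since $\nu_i$ is normal to $\Gamma_i$, the tensor
$$(\operatorname{curl}M)_{kk'l}=\rd_kM_{k'l}-\rd_{k'}M_{kl}$$
has no singular part, and it is $O(\eta)$ in $H^\ep$. Modulo terms of the form $\nabla_y^2\operatorname{curl}M$,
$$\rd_C\rd_C\rd_kM_{AB}\equiv\rd_C\rd_C\rd_AM_{kB}\equiv\rd_C\rd_A\rd_BM_{kC}\equiv\rd_A\rd_B\rd_kM_{CC}.$$
Hence $r'_{AB}=\mathbf R_{AB}(M_{CC})-M_{AB}$ is $O(\eta)$ in $H^{1+\ep}(\Omega)$. With \eqref{eq:trX}, we obtain
\begin{equation}\label{eq:fixed}
X=\mathbf R\Big((\delta^{AB}-\gamma^{AB})X_{AB}-\ell^{-1}\mathcal Q(X+M,q)+r\Big)+r' .
\end{equation}

\pfstep{Step~3: Conclusion} Regard \eqref{eq:fixed} as an equation for $X$, with everything else fixed. By Lemmas~\ref{lem:exist}(2) and~\ref{lem:transport}, its right-hand side is a contraction on a ball of radius $O(\eta)$ in $H^{1+\ep}(\Omega)$. Let $X'$ be the fixed point.

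Both $X$ and $X'$ are in $L^2(\Omega)$, and both are $O(\eta)$ in $L^2$ along the integral curves of $\ell$. For $X'$ this follows from $H^{1+\ep}\subset L^2_sL^\infty_y$. Subtracting the two equations gives $\|X-X'\|_{L^2}\ls\eta\|X-X'\|_{L^2}$. So $X=X'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:front}}

\pfstep{Step~1: The jump} We look for $a$ of the form
$$a=a_{AB}\,(\ud y^A-\ell^A\ud s)\otimes(\ud y^B-\ell^B\ud s),$$
which ensures that $a(n,\cdot)=0$. By Lemma~\ref{lem:jump}, it is enough to make \eqref{eq:jump} vanish on $(T_A,T_B)$. This is a linear equation
$$\ell(a_{AB})=\mathcal B_{AB}^{A'B'}a_{A'B'},\qquad\mathcal B=c\cdot(\chi,q).$$
By Lemma~\ref{lem:chi}, $\|\mathcal B\|_\cP\ls\eta$. We solve it with initial value $\ao_j$ by a Neumann series, using Lemma~\ref{lem:transport}. The same lemma gives the bounds for $a$ in (F2) and (F3). Property (F4) holds because the support of $a$ moves along $\ell$.

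At $s=0$ we have $\nabla f=\omega_j$ and $\ell=\rd_s$, by Definition~\ref{def:data}(2). So $(\nabla f,a)$ joins continuously to $(\omega_j,\ao_j)$. Beyond $\Omega$, we extend $f-s$ and $a$ by a higher order reflection and a cutoff. We have obtained a $j$-front.

\pfstep{Step~2: The tangential equations} By Lemma~\ref{lem:jump}, it remains to show that the jet $(g,q)|_f$ has $\cT=0$. We work locally, away from the $\Gamma_i$ and from $s=0$. Then $q\in H^1$ near the graph.

Let $\cT^\tau$ be computed on the graph of $f+\tau$. For almost every small $\tau>0$, \eqref{eq:T} gives
$$\cT^\tau_{kl}=\tfrac12\big(g(n,n)\,(\rd_t^2g)(T_k,T_l)\big)\big|_{f+\tau}.$$
Here $|g(n,n)|\ls\tau^{1/2}$. By the Cauchy--Schwarz inequality, the average of the right-hand side over $0<\tau<r$ tends to zero in $L^2_{loc}$ as $r\to0$. On the other hand, $q|_{f+\tau}\to q|_f$ in $L^2_{loc}$, and $g|_{f+\tau}\to g|_f$ in $C^0\cap H^1_{loc}$. Since $\nabla f\in H^1_{loc}$, it follows that $\cT^\tau\to\cT$ as distributions. So $\cT=0$, and (1) is proved.

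\pfstep{Step~3: Causality} Let $\mu=\min(f,f')$, and fix a point with $s>0$ at which $\mu\le\min(f_i,T-1)$. Subtracting the two equations \eqref{eq:eikonal} gives
$$\big|(\rd_s+v\cdot\nabla_y)(f-f')\big|\ls\big|g|_f-g'|_{f'}\big| ,$$
where $v$ is continuous and $O(\eta)$. Follow an integral curve of $\rd_s+v\cdot\nabla_y$ back to $s=0$. By transversality, $\mu\le f_i$ along it. (If $\omega_i=\omega_j$, the sign of $\mu-f_i$ is constant.) So $g|_\mu=g'|_\mu$ along the curve, and the right-hand side is at most
$$\big|g|_f-g|_{f'}\big|+\big|g'|_f-g'|_{f'}\big| .$$
Apply (S3) on the curves which interpolate linearly between the two lifts. It shows that the integral of this expression is $\ls\eta\sup|f-f'|$, with the supremum taken along the curve. Hence $f=f'$ on the curve.

The set where $\mu\le\min(f_i,T-1)$ is thus invariant under the backward flow of $\ell$, and the two transport equations coincide on it. So $a=a'$ there. This proves (2).\qed

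\section{Putting everything together: Proof of Theorem~\ref{thm:main}}\label{sec:induction}

\subsection{The induction}

Let $T_I=R_1+3(N-|I|)$, and abbreviate $I\setminus\{i\}$ to $I-i$.

\begin{proposition}\label{prop:induction}
For each $I$ there is an $I$-spacetime $(g_I,Z_I)$ up to time $T_I$, with the following properties. For $j\notin I$, let $(f_j^I,a_j^I)$ be the front given by Proposition~\ref{prop:front}. For $j\in I$, the $j$-front of the spacetime is $(f_j^I,a_j^I):=(f_j^{I-j},a_j^{I-j})$. Whenever $i\in I$ and $j\ne i$,
\begin{align}
(g_I,Z_I)&=(g_{I-i},Z_{I-i})&&\text{on }\{0\le t\le\min(f_i^I,T_I)\},\label{eq:C1}\\
(f_j^I,a_j^I)&=(f_j^{I-i},a_j^{I-i})&&\text{wherever }\min(f_j^I,f_j^{I-i})\le\min(f_i^I,T_{I-j}-1).\label{eq:C2}
\end{align}
\end{proposition}

\begin{proof}
Suppose that the proposition holds for all proper subsets of $I$. (There is nothing to assume if $I=\emptyset$.) Write $T=T_I$. The fronts $f_i=f_i^I$, $i\in I$, are already defined up to time $T+2$. In Steps~1 and~2 we consider only times up to $T+2$.

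\pfstep{Step~1: The earlier spacetimes are consistent} Let $i,j\in I$ be distinct, and let $K=I\setminus\{i,j\}$. We first prove \eqref{eq:C2}. Note that $f_j^I=f_j^{I-j}$ and $f_j^{I-i}=f_j^K$. Let $\mu=\min(f_j^I,f_j^K)$, and suppose that $\mu\le f_i^I$.

If $\mu>f_i^K$, then $f_i^K<f_j^K$. So \eqref{eq:C2} for the set $I-i$, with $i$ and $j$ exchanged, gives $f_i^I=f_i^K<\mu$. This is a contradiction. Hence $\mu\le f_i^K$, and \eqref{eq:C2} for the set $I-j$ gives the claim.

Next suppose that $t\le\min(f_i^I,f_j^I)$. If $f_j^K<t$, then \eqref{eq:C2} gives $f_j^I=f_j^K<t$, which is impossible. So $t\le f_j^K$, and in the same way $t\le f_i^K$. By \eqref{eq:C1} for $I-i$ and $I-j$, both of these spacetimes equal $(g_K,Z_K)$ at such points.

Put $F=\max(0,\max_{i\in I}f_i)$. We define $(g,Z)$ on $\{0\le t\le F\}$ by \eqref{eq:C1}, and at $t=0$ by the data for $I$. We have just seen that this is consistent. Define $w$ as in Definition~\ref{def:I}, and let $v=w-\wo_I$, where $\wo_I$ is regarded as independent of $t$. By \eqref{eq:C2},
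$$v=v_{I-i}:=w_{I-i}-\wo_{I-i}\qquad\text{on }\{0\le t\le f_i^+\},\quad f_i^+=\max(f_i,0).$$

\pfstep{Step~2: Data on the boundary of the new region} For each nonempty $S\subset I$, choose an element $i(S)\in S$ and put $f_S=\min_{i\in S}f_i^+$. For any function $\varphi$ of one variable,
$$\varphi\big(\max_it_i\big)=\sum_{S\ne\emptyset}(-1)^{|S|+1}\varphi\big(\min_{i\in S}t_i\big).$$
So for any $h$ with values in $[0,T+2]$,
\begin{equation}\label{eq:inclusion}
v|_{\min(h,F)}=\sum_{S\ne\emptyset}(-1)^{|S|+1}\,v_{I-i(S)}\big|_{\min(h,f_S)} .
\end{equation}
Suppose that $h$ is tame, and achronal where $h\le F$. Then $\min(h,f_S)$ is tame by Lemma~\ref{lem:tame}, and it is achronal for $g_{I-i(S)}$. By (S2), the right-hand side of \eqref{eq:inclusion} is $O(\eta)$ in $H^{1+}$. In particular, no singularity appears at the edges of the graph of $F$.

Take $h\equiv T+2$, write $F'=\min(F,T+2)$, and put
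$$\psi=g|_{F'},\qquad q_0=v|_{F'}+\wo_I+\sum_{i\in I}J_i .$$
Then $\psi$ is in $C^{1/2}$, and $\|\psi-\m\|_{L^2}+\|q_0\|_{H^{1+}}\ls\eta$.

Up to a null set, $\{F<T+2\}$ is the union of the open faces on which only one of the functions $0$, $f_i$ attains the maximum. On the face $F=f_j$, \eqref{eq:C2} shows that $q_0=q_{I-j}|_{f_j}+J_j$. This face is null, and $\cT=0$ on it by Proposition~\ref{prop:front}(1). There we take $b=0$. On the face $F=0$, which is a polyhedron, $q_0$ is given by the data for $I$. There we choose a spatial tensor $b$ such that \eqref{eq:T} vanishes.

Finally we choose $\beta$ so that $E=0$. By Lemma~\ref{lem:tame}, $\|(b,\beta)\|_{H^{0+}}\ls\eta$. Since $\psi$ is continuous, and $(\psi,q_0)$ is a jet on each face, it is a jet on $\{F<T+2\}$.

\pfstep{Step~3: Filling in the new region} Theorem~\ref{thm:goursat} now applies. Let $(g^*,Z^*)$ be the solution, with $q^*=(\rd g^*,Z^*)$. We put $(g,Z)=(g^*,Z^*)$ on $\{F<t\le T\}$. The metric $g$ is continuous, and it is $O(\eta)$ close to $\m$ in $C^{1/2}$.

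Let $F_T=\min(F,T)$. Since $q^*|_F=q_0$ where $F\le T$, every $h$ with values in $[0,T]$ satisfies
\begin{equation}\label{eq:split}
v|_h=v|_{\min(h,F)}+q^*|_{\max(h,F_T)}-q^*|_{F_T}.
\end{equation}
If $h$ is tame and achronal for $g$, then the last two graphs are tame and achronal for $g^*$. So (S2) follows from \eqref{eq:inclusion} and Theorem~\ref{thm:goursat}(2).

Next take $h\equiv t$ in \eqref{eq:inclusion} and \eqref{eq:split}. This writes $v(t,x)$ as a sum of terms $u(\min(t,h'(x)),x)$, $u(\max(t,h'(x)),x)$ and $u(h'(x),x)$. In each of them, $u$ is in $H^1$ and so is $u|_{h'}$. Hence $w\in H^1(U_T)$, and (S1) holds.

For (S3), we write almost everywhere
$$q=q^*\prod_{i\in I}\one_{\{t>f_i\}}+\sum_{S\ne\emptyset}(-1)^{|S|+1}\,q_{I-i(S)}\prod_{i\in S}\one_{\{t\le f_i\}} .$$
Let $j\notin I$. On $\{|t-\fo_j|\le d\}$, the indicators with $\omega_i=\omega_j$ are constant. Any other indicator can be replaced by a Lipschitz function at a scale $r$. The two differ on a part of length $O(r)$ of each $\omega_j$-curve. Taking $r$ to be a large negative power of $\lambda$, we see that multiplication by the indicator preserves approximability. So (S3) follows from the inductive hypothesis and Theorem~\ref{thm:goursat}(3).

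Thus $(g,Z)$ is an $I$-spacetime which satisfies \eqref{eq:C1}. For $j\notin I$, \eqref{eq:C2} follows from Proposition~\ref{prop:front}(2).
\end{proof}

\subsection{Propagation of the constraints}

Now take $I=\{1,\dots,N\}$, and drop it from the notation. Let
$$\cK'=\{t\ge0,\ (R'/R_0)\,t+|x|<R'\}\supset\cK .$$
For small $\eta$, the lateral boundary of $\cK'$ is spacelike.

\begin{lemma}\label{lem:Z}
We have $Z=0$ in $\cK'$.
\end{lemma}

\begin{proof}
\pfstep{Step~1: The initial slice} Contract the trace-reversed form of \eqref{eq:Z4} with $\ud t$. Off the fronts, this expresses $\rd_tZ$ as a combination of $\nabla Z$, $Z\,\rd g$ and the constraint quantities of the time slice. These involve only $q$ and $\nabla q$.

By (S2) and $w\in H^1$, we have $w(\tau)\to\wo$ in $H^1(\R^3)$ as $\tau\to0$. The data satisfy $Z=0$, and they satisfy the constraints off the planes for $|x|<R'$. Hence
\begin{equation}\label{eq:Z0}
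\|(Z,\rd Z)(\tau)\|_{L^2(\{|x|<R'\})}\to0
\end{equation}
as $\tau\to0$ outside a null set.

\pfstep{Step~2: One cell at a time} For each set $K$, consider the cell
$$C_K=\cK'\cap\{t>f_i\text{ for }i\in K,\ \ t<f_j\text{ for }j\notin K\}.$$
Remove the indices $j\notin K$ one by one, using \eqref{eq:C1} and \eqref{eq:C2}. This shows that on $C_K$, the pair $(g,Z)$ is the solution $\Theta^*(\tilde g,\Gamma(\tilde g))$ produced by Theorem~\ref{thm:goursat} at the stage $K$. The null part of the past boundary of $C_K$ lies on the graph $F$ of that stage. By induction on $|K|$, the trace of $Z$ vanishes on this part.

The contracted Bianchi identity gives $\Box_{\tilde g}\tilde Z_\mu+\Ric_\mu^\nu\tilde Z_\nu=0$ for $\tilde Z=\Gamma(\tilde g)$. The second derivatives of $\tilde g$ enter the operator $\Box_{\tilde g}$ on $1$-forms only through $\tilde g^{\mu\nu}\rd_\mu\Gamma^\rho_{\nu\lambda}$. Up to quadratic terms in $\rd\tilde g$, this is a combination of $\rd\tilde Z$ and the Ricci tensor, and the latter equals $D_{(\mu}\tilde Z_{\nu)}$. Hence
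$$|P\tilde Z|\ls|\rd\tilde g|\,|\rd\tilde Z|+|\rd\tilde g|^2|\tilde Z| .$$
The underlying identity extends to rough solutions, by mollifying the data in Theorem~\ref{thm:ST}.

We apply the energy identity for $\tilde Z$ on $\Theta(C_K\cap\{t>\tau\})$, adding $|\tilde Z|^2$ to the energy. The future boundary is achronal, so its flux has the good sign. On the null part of the past boundary, the flux \eqref{eq:flux} contains only tangential derivatives, so it vanishes. On $\{t=\tau\}$, the flux tends to zero by \eqref{eq:Z0}. Since $\rd\tilde g\in L^2L^\infty$, Gr\"onwall's inequality gives $Z=0$ in $C_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (1) and (2) follow from (F1), (F2), (S1), and (S2) applied to the time slices. By Lemma~\ref{lem:Z}, $\Ric(g)=0$ in $\cK$ away from the fronts. Part (3) then follows from \eqref{eq:sing}.

For (4), Proposition~\ref{prop:front}(1) and \eqref{eq:C1} show that the tangential part of \eqref{eq:jump} vanishes on each front, with $Z=0$. Both $a$ and $D_na$ annihilate $n$, so their traces can be computed with $\gamma$. Taking the $\gamma$-trace gives
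$$n(\tr_ga)+\tfrac12(\theta+2\kappa)\tr_ga+\tfrac12\theta\,\tr_ga=0 .$$
This is \eqref{eq:conservation}. Its coefficient is integrable along the generators by Lemma~\ref{lem:exist}(1), and the statements about the sign of $\sigma_j$ follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIT} A.~Ai, M.~Ifrim, and D.~Tataru. The time-like minimal surface equation in Minkowski space: low regularity solutions. arXiv:2110.15296, 2021.

\bibitem{BW} C.~B\"ar and R.~Tagne Wafo. Initial value problems for wave equations on manifolds. arXiv:1408.4995, 2014.

\bibitem{BI} C.~Barrab\`es and W.~Israel. Thin shells in general relativity and cosmology: the lightlike limit. {\em Phys. Rev. D}, 43:1129--1142, 1991.

\bibitem{Z4} C.~Bona, T.~Ledvinka, C.~Palenzuela, and M.~\v{Z}\'a\v{c}ek. General-covariant evolution formalism for numerical relativity. {\em Phys. Rev. D}, 67:104005, 2003.

\bibitem{CET} P.~Constantin, W.~E, and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. {\em Comm. Math. Phys.}, 165:207--209, 1994.

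\bibitem{CG} S.~Czimek and O.~Graf. The spacelike-characteristic Cauchy problem of general relativity in low regularity. arXiv:1909.07355, 2019.

\bibitem{DtH} T.~Dray and G.~'t~Hooft. The effect of spherical shells of matter on the Schwarzschild black hole. {\em Comm. Math. Phys.}, 99:613--625, 1985.

\bibitem{Hormander} L.~H\"ormander. A remark on the characteristic Cauchy problem. {\em J. Funct. Anal.}, 93:270--277, 1990.

\bibitem{HL} C.~Huneau and J.~Luk. High-frequency solutions to the Einstein equations. arXiv:2404.07659, 2024.

\bibitem{IKT} H.~Inci, T.~Kappeler, and P.~Topalov. On the regularity of the composition of diffeomorphisms. {\em Mem. Amer. Math. Soc.}, 226(1062), 2013.

\bibitem{JW} A.~Jonsson and H.~Wallin. Function spaces on subsets of $\R^n$. {\em Math. Rep.}, 2(1), 1984.

\bibitem{KP} K.~A. Khan and R.~Penrose. Scattering of two impulsive gravitational plane waves. {\em Nature}, 229:185--186, 1971.

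\bibitem{KR} S.~Klainerman and I.~Rodnianski. Rough solutions of the Einstein-vacuum equations. {\em Ann. of Math. (2)}, 161:1143--1193, 2005.

\bibitem{KRS} S.~Klainerman, I.~Rodnianski, and J.~Szeftel. The bounded $L^2$ curvature conjecture. {\em Invent. Math.}, 202:91--216, 2015.

\bibitem{LR1} J.~Luk and I.~Rodnianski. Local propagation of impulsive gravitational waves. {\em Comm. Pure Appl. Math.}, 68:511--624, 2015.

\bibitem{LR2} J.~Luk and I.~Rodnianski. Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations. {\em Camb. J. Math.}, 5:435--570, 2017.

\bibitem{LR3} J.~Luk and I.~Rodnianski. High-frequency limits and null dust shell solutions in general relativity. arXiv:2009.08968, 2020.

\bibitem{LVdM1} J.~Luk and M.~Van de Moortel. Nonlinear interaction of three impulsive gravitational waves I: main result and the geometric estimates. arXiv:2101.08353, 2021.

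\bibitem{LVdM2} J.~Luk and M.~Van de Moortel. Nonlinear interaction of three impulsive gravitational waves II: the wave estimates. {\em Ann. PDE}, 9, 2023.

\bibitem{MzH} H.~M\"uller zum Hagen. Characteristic initial value problem for hyperbolic systems of second order differential equations. {\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 53:159--216, 1990.

\bibitem{Nicolas} J.-P. Nicolas. On Lars H\"ormander's remark on the characteristic Cauchy problem. arXiv:math/0504481, 2005.

\bibitem{RR} J.~Rauch and M.~Reed. Singularities produced by the nonlinear interaction of three progressing waves; examples. {\em Comm. Partial Differential Equations}, 7:1117--1133, 1982.

\bibitem{Redmount} I.~H. Redmount. Blue-sheet instability of Schwarzschild wormholes. {\em Progr. Theoret. Phys.}, 73:1401--1426, 1985.

\bibitem{Rendall} A.~D. Rendall. Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations. {\em Proc. Roy. Soc. London Ser. A}, 427:221--239, 1990.

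\bibitem{ST} H.~F. Smith and D.~Tataru. Sharp local well-posedness results for the nonlinear wave equation. {\em Ann. of Math. (2)}, 162:291--366, 2005.

\bibitem{Synge} J.~L. Synge. A model in general relativity for the instantaneous transformation of a massive particle into radiation. {\em Proc. Roy. Irish Acad. Sect. A}, 59:1--13, 1957.

\bibitem{Touati} A.~Touati. The reverse Burnett conjecture for null dusts. arXiv:2402.17530, 2024.

\end{thebibliography}

\end{document}
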